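\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\theoremstyle{definition}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb R}
\newcommand{\Sp}{\mathbb S}
\newcommand{\HH}{\mathcal H}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\D}{\mathcal D}
\newcommand{\X}{\mathcal X}
\newcommand{\Y}{\mathcal Y}
\newcommand{\LL}{\mathcal L}
\newcommand{\C}{\mathbf C}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\DeclareMathOperator{\Lip}{Lip}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\osc}{osc}
\DeclareMathOperator{\id}{id}

\begin{document}
\title[An epiperimetric inequality for soap bubble clusters]{A logarithmic epiperimetric inequality for soap bubble clusters in dimension four}
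\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a logarithmic epiperimetric inequality, for energies of either sign, at every perimeter minimizing conical partition of $\R^4$. The cross-sections of these cones are in general singular, with triple curves and tetrahedral points.

It follows that soap bubble clusters in $\R^4$, and more generally almost minimizing partitions, have a unique blow-up at every point. Near every point they are the image of the blow-up under a bi-Lipschitz map with constant arbitrarily close to $1$. For a given number of chambers, only finitely many densities and finitely many bi-Lipschitz types of singularities occur.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Minimizing clusters}
Fix $N\ge2$. A \emph{partition} of an open set $\Omega\subset\R^d$ is an $N$-tuple $\E=(E_1,\dots,E_N)$ of sets of locally finite perimeter which, up to null sets, are disjoint and cover $\Omega$. We call $E_i$ the chamber with label $i$; it may be empty. The perimeter of $\E$ is $P(\E;A)=\frac12\sum_iP(E_i;A)$. Given $\Lambda\ge0$ and $\mu\in(0,1]$, we say that $\E$ is a \emph{$(\Lambda,\mu)$-minimizer} if
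\begin{equation}\label{min}
P(\E;B_r(x))\le P(\E';B_r(x))+\Lambda r^{d-1+\mu}
\end{equation}
whenever $B_r(x)\Subset\Omega$, $r\le1$, and $\E'=\E$ outside a compact subset of $B_r(x)$.

The main examples are the clusters of least perimeter enclosing prescribed volumes, the exterior being one of the chambers \cite{Alm,Mag}. Locally, the class also contains such clusters in the sphere and in hyperbolic space, read in a conformal chart, and the hypersurfaces that minimize area modulo $3$.

The purpose of this paper is to describe the \emph{interface} $K(\E)=\Omega\cap\bigcup_i\partial E_i$ near every one of its points when $d=4$.

\subsection{Blow-ups and the energy $W$}
A \emph{blow-up} of $\E$ at $x$ is an $L^1_{loc}$ limit of $(\E-x)/r$ along a sequence $r\to0$. Every blow-up is a \emph{minimizing cone}, that is, a dilation invariant partition satisfying \eqref{min} with $\Lambda=0$. Its perimeter in $B_1$ equals the density $\Theta(\E,x)=\lim_{r\to0}r^{1-d}P(\E;B_r(x))$.

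Let $\Sp=\partial B_1\subset\R^4$. For partitions $c,c'$ of $\Sp$ we write $P(c)$ for the perimeter of $c$ in $\Sp$, and $d(c,c')$ for the measure of the set where the two labels differ. Let $\mathcal K_c$ be the set of partitions of $B_1$ with trace $c$. It contains the cone $z$ over $c$, and $P(z;B_1)=P(c)/3$. Given a minimizing cone $\C$ in $\R^4$, we call its trace $\Gamma$ the \emph{link}, and we put
\[
W(\zeta)=P(\zeta;B_1)-P(\C;B_1).
\]

\subsection{State of the art}
Almgren \cite{Alm} proved that minimizing clusters exist and are smooth almost everywhere. In $\R^3$, Taylor \cite{Tay} established Plateau's laws: near each point the interface is a $C^{1,\alpha}$ image of a plane, of the cone $Y$ made of three half-planes, or of the cone $T$ over the edges of a regular tetrahedron. David \cite{Dav} gave another proof, in a form that is uniform along sequences; see also \cite{LM}. Boundary cones in $\R^3$ are studied in \cite{DG}.

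In higher dimension, Simon \cite{Sim93} proved regularity near $Y\times\R^{d-3}$, and Colombo, Edelen and Spolaor \cite{CES} near $T\times\R^{d-3}$. Together with \cite{NV}, this describes a minimizing cluster outside a closed set of locally finite $\HH^{d-4}$ measure. In $\R^4$ a locally finite set of points is left, and new cones do appear in this dimension. Two examples are the cones over the two-dimensional skeleta of the regular simplex \cite{LaM} and of the hypercube \cite{Bra}. No classification is available. To our knowledge, uniqueness of the blow-up and the local structure of the cluster at such points have remained open.

The general uniqueness theorems require a smooth link. This is the case for Simon's theorem \cite{Sim83}, and for the logarithmic epiperimetric inequality of Engelstein, Spolaor and Velichkov \cite{ESV}; see \cite{CV} for the analogue in the one-phase problem. They say nothing at the singular points of clusters in $\R^4$, where a minimizing cone with smooth link is a hyperplane.

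\subsection{Main results}
Our first result holds at every minimizing cone in $\R^4$, with no assumption of integrability or regularity.

\begin{theorem}[Logarithmic epiperimetric inequality]\label{thm1}
Let $\C$ be a minimizing cone in $\R^4$ with link $\Gamma$. There are $\delta,\kappa>0$ and $\beta\in(0,1)$ with the following property. If $c$ is a partition of $\Sp$ with finite perimeter and $d(c,\Gamma)\le\delta$, and $z$ is the cone over $c$, then some $\zeta\in\mathcal K_c$ satisfies
\[
W(\zeta)\le W(z)-\kappa\min\{|W(z)|,|W(z)|^{1+\beta}\}.
\]
\end{theorem}

The inequality covers negative energies as well, and so it gives a gap on both sides of each density.

\begin{proposition}[Density gap]\label{gap}
For each $N$, the densities of the minimizing cones in $\R^4$ form a finite set. Their links fall into finitely many classes up to bi-Lipschitz homeomorphisms of $\Sp$. The constants in Theorem \ref{thm1} can be chosen to depend only on $N$.
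\end{proposition}

The main application is the following four-dimensional counterpart of Taylor's theorem.

\begin{theorem}\label{thm2}
Let $\E$ be a $(\Lambda,\mu)$-minimizer in $\Omega\subset\R^4$ and let $x_0\in K(\E)$.
\begin{enumerate}
\item The blow-up $\C$ of $\E$ at $x_0$ is unique, and for small $r$
\[
\sum_i\big|\big(r^{-1}(E_i-x_0)\,\triangle\, C_i\big)\cap B_1\big|\le C|\log r|^{-\frac{1-\beta}{2\beta}},
\]
where $C_i$ are the chambers of $\C$.
\item For every $\eta>0$ there are $r>0$ and a homeomorphism $\Psi$ of $B_r(x_0)$, with $\Psi(x_0)=x_0$ and $\Lip(\Psi-\id)\le\eta$, which carries each $x_0+C_i$ onto $E_i$.
\item At all points of $K(\E)\setminus\{x_0\}$ close to $x_0$, the interface of the blow-up is a hyperplane, $Y\times\R$ or $T\times\R$.
\end{enumerate}
\end{theorem}

We do not classify the cones, and we make no claim for $d\ge5$.

The scheme of the proof comes from the thin and fractional obstacle problems, as treated by Colombo, Spolaor and Velichkov \cite{CSV} and by Carducci \cite{Car}. One splits the trace into finitely many low modes and a remainder, raises the homogeneity of the remainder, and uses both signs of the energy to get a gap. We handle the low modes by the \L ojasiewicz inequality, as in \cite{Sim83,ESV}. We regularize the trace by a penalization in the spirit of \cite{CL}.

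The singularities of the link call for two further ideas. First, we fold all the faces of $\Gamma$ onto a single triangle, which turns the area of nearby complexes into a local analytic functional. This extends to vertices the folding along a triple curve used in \cite{KNS}. Second, rotations are Jacobi fields of degree one at each vertex. Because of this resonance, the Jacobi operator is not invertible in H\"older spaces, even modulo its kernel. We identify the obstruction as a torque, and show that the torque cannot obstruct the nonlinear equation (Lemma \ref{torque}).

\subsection{Structure of the paper}
\begin{itemize}
\item Section \ref{prel} collects the known results that we use, and parametrizes the complexes close to a link.
\item Section \ref{jac} is devoted to the Jacobi operator of the link.
\item Section \ref{epi} contains the proof of Theorem \ref{thm1}.
\item Section \ref{sgap} contains the proof of Proposition \ref{gap}.
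\item Section \ref{final} contains the proof of Theorem \ref{thm2}.
\end{itemize}

\section{Preliminaries}\label{prel}

\subsection{Almost minimizers}
The following facts are standard; see \cite[Part IV]{Mag}, and \cite{Whi} for the stratification. The proof of (1) is recalled in the appendix.

\begin{proposition}\label{basic}
Let $\E$ be a $(\Lambda,\mu)$-minimizer in $\Omega\subset\R^d$.
\begin{enumerate}
\item There is $\eta_0(d,N)>0$ such that, if $\Lambda r^\mu\le\eta_0$ and $|E_i\cap B_r(x)|\le\eta_0r^d$, then $|E_i\cap B_{r/2}(x)|=0$. Hence the chambers can be taken open, with $P(\E;A)=\HH^{d-1}(K(\E)\cap A)$. The labels that occur in any blow-up at $x$ are exactly those with $x\in\overline{E_i}$.
\item A sequence of $(\Lambda_k,\mu)$-minimizers with $\Lambda_k\to\Lambda$ has a subsequence converging in $L^1_{loc}$ to a $(\Lambda,\mu)$-minimizer. The perimeter measures converge weakly, and the closures of the chambers converge locally in the Hausdorff sense.
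\item At every point outside a countable set, some blow-up is invariant along a line. A minimizing cone with the same density at $q\neq0$ and at $0$ is invariant along $q$. A minimizing cone that is invariant along a line is the product of this line and a minimizing cone in $\R^{d-1}$.
\end{enumerate}
\end{proposition}

\subsection{Fans and Taylor's theorem}
For a set $I$ of at most four labels, let $V_I=\{y\in\R^I:\sum y_i=0\}$, which we also identify with $\R^I$ modulo constants. An \emph{$I$-fan} $F$ is an isometric copy of the partition of $V_I\times\R^{d+1-|I|}$ into the chambers $\{y_i>y_j\ \text{for all }j\ne i\}$. For $d=3$ and $|I|=2,3,4$ its interface is a plane, $Y$ or $T$. For $J\subset I$ we put $F_J=\{y_j=\max_iy_i\text{ for all }j\in J\}$, and we call $F_I$ the \emph{spine}.

We say that a map $y:O\to V_I$ \emph{defines} a partition on $O$ if only labels in $I$ occur in $O$, and the closure of the chamber $i$ is $\{y_i=\max_jy_j\}$.

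\begin{theorem}[Taylor \cite{Tay}; David \cite{Dav}, see also \cite{LM}]\label{taylor}
The minimizing cones in $\R^3$ are the fans. There are $\alpha_0,\delta_0\in(0,1)$ and $C_0$ with the following property. Let $\E$ be a $(\delta_0,1)$-minimizer in $B_2\subset\R^3$ which is $\delta_0$-close in $L^1(B_2)$ to an $I$-fan, and has the same density at $0$ as this fan. Then, in $B_{\delta_0}$, $\E$ is the image of an $I$-fan under a diffeomorphism $\psi$ with $\psi(0)=0$, such that $\psi$ and $\psi^{-1}$ have $C^{1,\alpha_0}$ norm at most $C_0$.
\end{theorem}

The sources treat almost minimal sets in the sense of Almgren, under closeness in the Hausdorff distance and in area. These hypotheses follow from Lemma \ref{almgren} and Proposition \ref{basic}. We fix once and for all $0<\alpha<\min\{\alpha_0,\frac12\}$.

We also use a topological fact. Let $\Sigma_I\subset V_I$ be the simplex whose vertices are the projections of the vectors $e_i$. A face of $\Sigma_I$ that omits the vertex $i$ has positive distance from the chamber $i$. So the Knaster--Kuratowski--Mazurkiewicz lemma gives an absolute constant $c_0>0$ such that:
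\begin{itemize}
\item[(KKM)] if closed sets $A_i$, $i\in I$, cover $\Sigma_I$, and each $A_i$ lies within distance $c_0$ of the chamber $i$, then they have a common point in $\Sigma_I$.
\end{itemize}

\begin{lemma}\label{noholes}
Let $d\in\{3,4\}$, and let $(\Lambda,\mu)$-minimizers $\E_k$ converge to $\E$. If a blow-up of $\E$ at $q$ is an $I$-fan, then there are $q_k\to q$ such that a blow-up of $\E_k$ at $q_k$ is an $I$-fan.
\end{lemma}
\begin{proof}
For suitable arbitrarily small $s$ and large $k$, only labels in $I$ occur in $B_{s}(q)$, and there the chambers of $\E_k$ are close to those of the fan. Apply (KKM) to a copy of $\frac s2\Sigma_I$ centered near $q$. If $d=4$, choose this copy to avoid the countable set in Proposition \ref{basic}(3). We find a point whose blow-ups have exactly the labels $I$. One of these blow-ups is a fan, by Theorem \ref{taylor}.
\end{proof}

\subsection{Folding the link}
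From now on $\C$ is a minimizing cone in $\R^4$ with link $\Gamma$. We put
\[
A(c)=\inf_{\zeta\in\mathcal K_c}P(\zeta;B_1),\qquad \D(c)=\tfrac13P(c)-A(c)\ge0 .
\]
Changing the trace in a thin shell shows that
\begin{equation}\label{shell}
A(c)\le A(c')+d(c,c').
\end{equation}
Since $\D(\Gamma)=0$, it follows that
\begin{equation}\label{three}
P(\Gamma)\le P(c)+3d(c,\Gamma)\qquad\text{for every }c.
\end{equation}
We call a partition $c'$ of $\Sp$ \emph{tame} if $P(c')\le P(c)+6d(c,c')$ for every $c$. In stereographic charts, tame partitions are $(\Lambda,1)$-minimizers in dimension three, with a uniform $\Lambda$. In particular $\Gamma$ is locally a $C^{1,\alpha_0}$ image of a fan. Its \emph{faces} $\Gamma_{ij}$, the intersections of the closures of two chambers, are compact $C^{1,\alpha_0}$ surfaces with corners.

Triangulate the triple curves, with the tetrahedral points among the vertices. Extend the triangulation to the faces and pass to the barycentric subdivision. We obtain a fixed triangle $\Delta\subset\R^2$ and finitely many $C^{1,\alpha_0}$ embeddings $\sigma_\tau:\Delta\to\Sp$, $\tau\in\mathcal T$, whose images triangulate $K(\Gamma)$. If two triangles share an edge or a vertex, this is the image of the same side or corner of $\Delta$, and the two maps agree there. If $\tau$ lies in $\Gamma_{ij}$ with $i<j$, let $\nu_\tau(x)$ be its unit normal in $\Sp$ at $\sigma_\tau(x)$, pointing into the chamber $i$.

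Let $U=\R^{\mathcal T}$ and $\mathbb X=(\R^4)^{\mathcal T}$. For $u\in U$ we write $u_\tau=u_{ij}=-u_{ji}$. For each side $S$ of $\Delta$ we define two subspaces.
\begin{itemize}
\item $\mathbb X_S$ consists of the $X$ with $X_\tau=X_{\tau'}$ whenever $\sigma_\tau=\sigma_{\tau'}$ on $S$.
\item $U_S$ is given by one condition for each edge over $S$. If the edge is interior to a face, its two triangles carry the same value. If it lies on a triple curve, its three triangles satisfy $u_{ij}+u_{jk}+u_{ki}=0$.
\end{itemize}
The map $\mathsf n(x):\mathbb X\to U$, $X\mapsto(\nu_\tau(x)\cdot X_\tau)_\tau$, is onto. In a fan the normal of the face $ij$ is $(e_i-e_j)/\sqrt2$. Hence $\mathsf n(x)$ maps $\mathbb X_S$ onto $U_S$ if $x\in S$, and it maps $\mathbb X_S\cap\mathbb X_{S'}$ onto $U_S\cap U_{S'}$ if $x$ is the corner $S\cap S'$.

A point lies on at most two sides, and any two subspaces of $U$ are spanned by subsets of a common basis. So $\mathsf n(x)$ has a right inverse that sends $U_S$ into $\mathbb X_S$ for each side $S$ containing $x$. Patching finitely many of these inverses by a fine partition of unity, we get a smooth family of linear maps $R(x):U\to\mathbb X$ such that
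\begin{equation}\label{R}
R(x)U_S\subset\mathbb X_S\ \text{ for }x\in S,\qquad |\mathsf n(x)R(x)-\mathrm{Id}|\le\tfrac12 .
\end{equation}

We call $u:\Delta\to U$ \emph{admissible} if $u(S)\subset U_S$ for each side $S$. Let $H$ and $\X$ be the spaces of admissible maps of class $H^1$ and $C^{1,\alpha}$. The space $\X$ is dense in $H$, because the corners have zero capacity. For $x\in\Delta$ and small $u\in U$ put
\[
\Phi_\tau(x,u)=\frac{\sigma_\tau(x)+(R(x)u)_\tau}{|\sigma_\tau(x)+(R(x)u)_\tau|}.
\]
If $u$ is admissible with small Lipschitz norm (which for us includes the supremum norm), then $Ru$ is a Lipschitz vector field on $K(\Gamma)$. Extend it to a field $X$ on $\Sp$ with comparable norm. The bi-Lipschitz map $\Phi_u=(\id+X)/|\id+X|$ carries $\Gamma$ to a partition $\Gamma_u$, which does not depend on the extension. We set
\[
\A(u)=P(\Gamma_u)=\sum_\tau\int_\Delta\big|\partial_1[\Phi_\tau(x,u(x))]\wedge\partial_2[\Phi_\tau(x,u(x))]\big|\,dx .
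\]

Now let $u(r)$, $0<r\le1$, be a family of admissible maps with small Lipschitz norm in the variables $(\log r,x)$. Extend $Ru$ jointly in these variables. Then $r\theta\mapsto r\Phi_{u(r)}(\theta)$ is a bi-Lipschitz map of $B_1$, and it carries $\C$ to a partition with trace $\Gamma_{u(1)}$. Its Jacobian along $K(\C)$ is at most $r^2J\Phi_{u(r)}\,(1+r^2|\partial_r\Phi_{u(r)}|^2)^{1/2}$. Therefore
\begin{equation}\label{sweep}
A(\Gamma_{u(1)})\le\int_0^1r^2\A(u(r))\,dr+C\int_0^1\|r\partial_ru(r)\|_{L^2(\Delta)}^2\,dr .
\end{equation}
Taking $u(r)=\pm\eps(1-r)\vf$ and using $\D(\Gamma)=0$, we see that $\A'(0)=0$.

\subsection{Partitions close to the link}
We show that the partitions $\Gamma_u$ include all those that are locally close to $\Gamma$. The parameter $t$ below will be needed in Section \ref{final}.

\begin{lemma}\label{gauge}
Fix $\ell>0$ and a finite open cover $\{O_a\}$ of $\Sp$ such that $\Gamma$ is defined on $O_a$ by a $C^{1,\alpha_0}$ submersion $y^a:O_a\to V_{I_a}$. Let $M$ be a point or a half-line, and let $\E$ be a partition of $M\times\Sp$. Suppose that on each set $(M\cap(t-\ell,t+\ell))\times O_a$, $t\in M$, it is defined by a map $\tilde y$ with $\|\tilde y-y^a\|_{\Lip}\le\eta$.

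If $\eta$ is small, the slices of $\E$ are $\Gamma_{u(t)}$, where $u(t)$ is admissible and $\|u\|_{\Lip(M\times\Delta)}\to0$ as $\eta\to0$. If $M$ is a point and the maps $\tilde y$ are bounded in $C^{1,\alpha_0}$, then so is $u$.
\end{lemma}
\begin{proof}
On each of these sets consider the functions $\tilde y_i-\max_j\tilde y_j$ for $i\in I_a$, and the constant $-1$ for the other labels. Patch them by a product partition of unity. We get functions $f_i\le0$ on $M\times\Sp$ with $\{f_i=0\}=\overline{E_i}$. Let $f_i^0$ be built in the same way from the $y^a$; it does not depend on $t$.

Near $\Gamma_{ij}$ only sets with $i,j\in I_a$ contribute, so the maxima cancel in $f_i-f_j$. There $f_i^0-f_j^0$ is of class $C^{1,\alpha_0}$, and $f_i-f_j$ differs from it by $O(\eta)$ in the Lipschitz norm. On $\Gamma_{ij}$ the gradient of $f^0_i-f^0_j$ is a positive multiple of the normal pointing into the chamber $i$, since this holds for each $y^a_i-y^a_j$.

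For $\tau\subset\Gamma_{ij}$ put $Q_\tau(t,x,u)=(f_i-f_j)(t,\Phi_\tau(x,u))$, and define $Q^0$ from $f^0$. Then $Q^0(x,0)=0$. The matrix $B(x)=\partial_uQ^0(x,0)$ is the product of a positive diagonal matrix and $\mathsf n(x)R(x)$, so it is invertible. Thus, for small $\eta$, the map $u\mapsto u-B(x)^{-1}Q(t,x,u)$ is a contraction of a small fixed ball of $U$. Its fixed point $u(t,x)$ is $O(\eta)$ and solves $Q=0$.

If $x\in S$ and $u\in U_S$, then the $\Phi_\tau(x,u)$ agree on triangles that share an edge over $S$. So $Q(t,x,\cdot)$, $Q^0(x,\cdot)$ and $B(x)$ preserve $U_S$, and $u(t,x)\in U_S$. Since $|\partial_xQ^0(x,u)|\le C|u|^{\alpha_0}$, we have $\|u\|_{\Lip}\le C\eta^{\alpha_0}$. The last assertion of the lemma follows from the implicit function theorem.

It remains to see that $\Phi=\Phi_{u(t)}$ maps each chamber of $\Gamma$ into the chamber of the slice with the same label. This is clear away from $K(\Gamma)$. Near a point of $K(\Gamma)$ with labels $I$, the map $y=(f_i^0)_{i\in I}$ is a submersion into $V_I$ that defines $\Gamma$; complete it to a chart. The map $g=(f_i(t,\Phi))_{i\in I}$ into $V_I$ is close to $y$ in the Lipschitz norm, and $g_i=g_j$ on $\Gamma_{ij}$. Start at a point of the chamber $i$ and increase $y_j$ until it equals $y_i$. This segment ends on $\Gamma_{ij}$, and $g_i-g_j$ decreases strictly along it. So $g_i>g_j$ at the starting point for all $j\ne i$, as required.
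\end{proof}

\begin{proposition}\label{param}
For every $\eta>0$ there is $\delta>0$ such that every tame partition $c$ with $d(c,\Gamma)\le\delta$ equals $\Gamma_u$ for some $u\in\X$ with $\|u\|_\X\le\eta$.
\end{proposition}
\begin{proof}
Let $c_k\to\Gamma$ be tame, and let $q\in\Sp$. By Lemma \ref{noholes}, Theorem \ref{taylor} applies to $c_k$ at points $q_k\to q$ and at a fixed small scale. So on a fixed neighborhood of $q$ the $c_k$ are defined by uniform submersions, bounded in $C^{1,\alpha_0}$. A subsequence converges in $C^1$ to a submersion that defines $\Gamma$. Cover $\Sp$ by finitely many such neighborhoods and apply Lemma \ref{gauge}. We get $c_k=\Gamma_{u_k}$, with $u_k$ bounded in $C^{1,\alpha_0}$ and tending to $0$ uniformly. Hence $u_k\to0$ in $\X$.
\end{proof}

\section{The Jacobi operator of the link}\label{jac}

Let $\Y$ be the Banach space of the functionals on $H$ of the form
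\[
\mathfrak F(\vf)=\int_\Delta G\cdot\nabla\vf+g\cdot\vf,\qquad G\in C^\alpha(\Delta),\quad g\in L^{2/(1-\alpha)}(\Delta),
\]
with the quotient norm. The integrand of $\A$ is an analytic function of $u,\nabla u$ and of $\sigma_\tau,\nabla\sigma_\tau,R,\nabla R$, and $C^\alpha$ is a Banach algebra. So $\A:\X\to\R$ and $\A':\X\to\Y$ are analytic near $0$. The form $a=\A''(0)$ is
\[
a(u,\vf)=\int_\Delta\mathsf A\nabla u\cdot\nabla\vf+\mathsf Bu\cdot\nabla\vf+\mathsf B\vf\cdot\nabla u+\mathsf Cu\cdot\vf ,
\]
with coefficients in $C^{\alpha_0}$. For small $u\in\X$ we have
\begin{equation}\label{hess}
|\A''(u)[w,w]-a(w,w)|\le C\|u\|_\X\|w\|_H^2 .
\end{equation}

\subsection{The frozen problems}
For $x\in\Delta$, let $\Delta_x$ be the tangent cone of $\Delta$ at $x$, and let $a_x(u,\vf)=\int_{\Delta_x}\mathsf A(x)\nabla u\cdot\nabla\vf$. The sets $D\sigma_\tau(x)\Delta_x$ fit together to form the interfaces of the tangent fans of $\Gamma$ at the points over $x$.

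An admissible map $\vf$ on $\Delta_x$ gives a vector field $Z_\vf$ on these interfaces, namely the projection of $R(x)\vf$ on the tangent spaces of $\Sp$. Its normal component is $\tilde\vf=\mathsf n(x)R(x)\vf$. By \eqref{R}, the correspondence $\vf\mapsto\tilde\vf$ is a bijection of the set of admissible maps.

The form $a_x$ is the second variation of the area of the fans along $Z=Z_\vf$. On a flat face with normal $\nu$ its density is $|\nabla(Z\cdot\nu)|^2+2\nu\cdot(\partial_1Z\times\partial_2Z)$. Write $\nu_{ij}=n_i-n_j$ with constant vectors $n_i$. Then the second terms add up to integrals of exact forms over the boundaries of the chambers. Hence, if $\vf$ has compact support,
\begin{equation}\label{frozen}
a_x(u,\vf)=\sum_{\text{faces}}\int\nabla\tilde u\cdot\nabla\tilde\vf .
\end{equation}
By a partition of unity this gives G\aa rding's inequality $a(u,u)\ge c\|\nabla u\|_{L^2}^2-C\|u\|_{L^2}^2$ on $H$.

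We write $\osc_\rho(v)$ for the integral of $|\nabla v-m|^2$ over the part of the domain in a ball of radius $\rho$, where $m$ is the mean of $\nabla v$ there. The description of the linear solutions in the next lemma expresses the known rigidity of the three cones (compare \cite{CES}).

\begin{lemma}\label{liouville}
Let $v\in H^1(\Delta_x\cap B_\rho)$ be admissible, with $a_x(v,\vf)=0$ for all admissible $\vf$ compactly supported in $B_\rho$. Then for $\theta\le1$
\[
\int_{B_{\theta\rho}}|\nabla v|^2\le C\theta^2\int_{B_\rho}|\nabla v|^2,\qquad\osc_{\theta\rho}(v)\le C\theta^3\osc_\rho(v).
\]
The linear solutions are those for which $\tilde v$ is, on each fan, the normal component of an infinitesimal rotation.
\end{lemma}
\begin{proof}
By \eqref{frozen}, on each fan $\tilde v$ is a sum of terms $r^\lambda\phi$ with $\lambda\ge0$. Here $-\phi''=\lambda^2\phi$ on the arcs of the net cut by the fan on the unit sphere. At a triple node the three values of $\phi$, oriented cyclically, have sum zero, and their outward derivatives are equal.

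Rotating the normal by a right angle, we view $\phi$ as a tangent vector field along the net. For $\lambda>0$ its divergence $\phi'$ is then a nonzero eigenfunction, with eigenvalue $\lambda^2$, of the Laplacian of the net with the conditions of continuity and Kirchhoff. Suppose that all arcs have length $l$ and that $\sin\lambda l\ne0$. Such an eigenfunction is determined by its values at the nodes. These form an eigenvector of the adjacency matrix with eigenvalue $3\cos\lambda l$. There are three cases.
\begin{itemize}
\item For the circle, $\lambda$ is an integer, and $\lambda=1$ has multiplicity $2$.
\item For $Y$ we have $l=\pi$, and the adjacency eigenvalues are $\pm3$. So $\lambda$ is an integer. For $\lambda=1$ the eigenfunctions are $b\cos s+b_k\sin s$ with $b_1+b_2+b_3=0$, so the multiplicity is $3$.
\item For $T$ we have $\cos l=-\frac13$, and the adjacency eigenvalues are $3,-1,-1,-1$. So the only $\lambda$ in $(0,\pi/l)$ is $1$, with multiplicity $3$. Note that $\pi/l>\frac32$.
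\end{itemize}
In each case the rotations account for the whole multiplicity of $\lambda=1$, and the other positive degrees exceed $\frac32$.

This proves the first estimate. It also bounds $\osc_{\theta\rho}(v)$ by $C\theta^3\int_{B_\rho}|\nabla(v-v_1)|^2$ for every linear solution $v_1$. The infimum of the last integral over $v_1$ is at most $C\osc_\rho(v)$. Otherwise a normalized sequence would converge to a linear solution at unit distance from all linear solutions.
\end{proof}

\subsection{Forces and torques}
Let $x$ be a corner of $\Delta$. The two sides of $\Delta_x$ correspond to rays $e$ of the tangent fans, one for each edge of the triangulation at a vertex $q$ over $x$. Let $y_e$ be the unit direction of $e$. Let $\mathcal N_e$ be the span of the normals of the faces containing $e$; it is a line or a plane. For each side $S$ at $x$, the projections of $Z_\vf$ on these spaces identify $U_S$ with $\bigoplus_{e\text{ over }S}\mathcal N_e$.

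Let $\mathfrak F\in\Y$ be given by $(G,g)$. By the divergence theorem there are unique vectors $\mathsf f_e\in\mathcal N_e$ such that
\begin{equation}\label{force}
\int_{\Delta_x}G(x)\cdot\nabla\vf=\sum_e\int_e\mathsf f_e\cdot Z_\vf\,d\HH^1
\end{equation}
for all admissible Lipschitz $\vf$ with compact support. The left-hand side is the limit of $\rho^{-2}\mathfrak F(\rho\vf((\cdot-x)/\rho))$, so it depends only on $\mathfrak F$. Letting $x$ range over the three corners, we define the \emph{forces} and the \emph{torques}
\[
\mathsf f(\mathfrak F)=(\mathsf f_e)_e,\qquad\mathsf t(\mathfrak F)=\Big(\sum_{e\text{ at }q}y_e\wedge\mathsf f_e\Big)_q .
\]
The space $\Y_0=\{\mathfrak F\in\Y:\mathsf t(\mathfrak F)=0\}$ is closed and has finite codimension.

\begin{lemma}\label{torque}
For small $u\in\X$,
\[
|\mathsf t(\A'(u))|\le C\|u\|_\X\,|\mathsf f(\A'(u))| .
\]
In particular $a(u,\cdot)\in\Y_0$ for every $u\in\X$.
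\end{lemma}
\begin{proof}
The tangent cone of $K(\Gamma_u)$ at $\Phi_u(q)$ is a union of planar sectors, one for each triangle at $q$. Let $y^u_e$ be the directions of its rays. Let $\mathsf f_e^u$ be the sum of the outward unit conormals of the sectors along the ray $y^u_e$. A sector with rays $y,y'$ and conormals $\eta,\eta'$ satisfies $y\wedge\eta+y'\wedge\eta'=0$. Hence
\begin{equation}\label{exact}
\sum_{e\text{ at }q}y_e^u\wedge\mathsf f_e^u=0 .
\end{equation}

For $\mathfrak F=\A'(u)$, the left-hand side of \eqref{force} is the first variation of these cones along the field $\partial_u\Phi_\tau(x,u(x))\vf$. It is therefore the sum of the integrals, over the rays, of the product of $\mathsf f_e^u$ with this field. The rays and the field differ from $e$ and $Z_\vf$ by a relative error $O(\|u\|_\X)$.

Moreover $\mathsf f^u_e$ makes an angle $O(\|u\|_\X)$ with $\mathcal N_e$. Indeed, it is tangent to $\Sp$ and orthogonal to $y_e^u$. If only two sectors meet along the ray, it is also orthogonal to the difference of their conormals.

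Comparing with \eqref{force}, we get $\sum|\mathsf f_e-\mathsf f^u_e|\le C\|u\|_\X\sum|\mathsf f^u_e|$. Together with \eqref{exact}, this proves the estimate. Since $\A'(0)=0$, it gives $\mathsf t(\A'(u))=O(\|u\|_\X^2)$, and the last assertion follows by differentiating at $0$.
\end{proof}

\subsection{Regularity of solutions}

\begin{proposition}\label{schauder}
If $u\in H$ and $a(u,\cdot)\in\Y_0$, then $u\in\X$.
\end{proposition}
\begin{proof}
\textbf{Step 1.} Let $G_0$ be a constant. We claim that the equation $a_x(v,\vf)=\int_{\Delta_x}G_0\cdot\nabla\vf$ has a linear admissible solution, provided that, if $x$ is a corner, $G_0$ has zero torque.

At interior points the right-hand side vanishes. On a side it is a constant force along a line. By \eqref{frozen}, this force is balanced by a map that vanishes on the line and is linear in the normal variable.

At a corner, a linear admissible map is determined by its values on the two sides. So $v\mapsto\mathsf f(a_x(v,\cdot))$ is a linear map between spaces of the same dimension. By Lemma \ref{torque}, applied to $v$ times a cut-off function, its range consists of forces with zero torque. By Lemma \ref{liouville}, its kernel is formed by the rotations. The adjoint of the torque map sends infinitesimal rotations to their normal components along the rays. So the rank of the torque map equals the dimension of this kernel. Counting dimensions proves the claim.

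\textbf{Step 2.} We now use Campanato's method \cite[Chapter 5]{GM}. Write the equation as
\[
\int\mathsf A\nabla u\cdot\nabla\vf=\int G'\cdot\nabla\vf+g'\cdot\vf,
\]
with $G'=G-\mathsf Bu$ and $|g'|\le|g|+C|\nabla u|+C|u|$. Let $\rho$ be less than the distance from $x$ to the sides that do not contain $x$. In $\Delta\cap B_\rho(x)$, let $v$ solve the frozen equation with a constant datum $G_0$, and with $v=u$ on $\partial B_\rho(x)$. It exists by \eqref{frozen}, and testing with $u-v$ gives
\begin{equation}\label{comp}
\int_{B_\rho}|\nabla(u-v)|^2\le C\int_{B_\rho}\big(\rho^{2\alpha_0}|\nabla u|^2+|G'-G_0|^2+\rho^2|g'|^2\big).
\end{equation}

First take $G_0=0$. Since $u\in L^p$ for all $p<\infty$, Lemma \ref{liouville} gives, for every $\eps>0$,
\[
\int_{B_{\theta\rho}}|\nabla u|^2\le C(\theta^2+\rho^{2\alpha_0})\int_{B_\rho}|\nabla u|^2+C\rho^{2-\eps}.
\]
We iterate this first at the corners, then at the points of the sides, and then at interior points, starting each time from the previous bound. We obtain $\int_{\Delta\cap B_\rho(x)}|\nabla u|^2\le C\rho^{2-\eps}$ for all $x$ and $\rho$. Thus $u$ is H\"older continuous with any exponent less than $1$, and $G'\in C^\alpha$.

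The affine map with the same values as $u$ at the corners belongs to $\X$. By Lemma \ref{torque} we may subtract it, and so assume that $u$ vanishes at the corners. Then $G'=G$ has zero torque there.

Now take $G_0=G'(x)$. By Step 1, $v$ is a linear map plus a solution of the homogeneous equation. For $\eps\le2(\alpha_0-\alpha)$, the right-hand side of \eqref{comp} is at most $C\rho^{2+2\alpha}$. Hence
\[
\osc_{\theta\rho}(u)\le C\theta^3\osc_\rho(u)+C\rho^{2+2\alpha}.
\]
Since $2+2\alpha<3$, the same iteration yields $\osc_\rho(u)\le C\rho^{2+2\alpha}$ at all points. By Campanato's characterization of H\"older spaces, $u\in C^{1,\alpha}(\Delta)$.
\end{proof}

\section{Logarithmic epiperimetric inequality}\label{epi}

\subsection{Decomposition of the trace}
By G\aa rding's inequality, the form $a$ has discrete spectrum in $L^2(\Delta;U)$. Let $\LL$ be the finite-dimensional span of the eigenfunctions with eigenvalue at most $0$. Let $\LL^\perp\subset H$ be its $L^2$-orthogonal complement. Then
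\begin{equation}\label{coercive}
a(w,w)\ge c\|w\|_H^2\qquad\text{for }w\in\LL^\perp .
\end{equation}
We regard $k\in\LL$ also as the functional $\vf\mapsto\int k\cdot\vf$, which has zero forces. By Proposition \ref{schauder}, $\LL\subset\X$.

\begin{lemma}\label{reduction}
There is an analytic map $\Upsilon$ from a neighborhood of $0$ in $\LL$ to $\X$ such that $\Upsilon(0)=0$, $\Upsilon(p)-p\in\LL^\perp$, and $\A'(\Upsilon(p))$ vanishes on $\LL^\perp$.
\end{lemma}
\begin{proof}
The linear map $(w,k)\mapsto a(w,\cdot)-k$ sends $(\X\cap\LL^\perp)\times\LL$ into $\Y_0$, by Lemma \ref{torque}. It is injective by \eqref{coercive}. It is also onto. Indeed, given $\mathfrak F\in\Y_0$, there is $w\in\LL^\perp$ with $a(w,\cdot)=\mathfrak F$ on $\LL^\perp$. Then $a(w,\cdot)-\mathfrak F\in\LL$, and $w\in\X$ by Proposition \ref{schauder}.

Write $\Y=\Y_0\oplus\Y_1$, with $\Y_1$ of finite dimension. The analytic implicit function theorem gives $w(p)$ and $k(p)$, vanishing at $0$, such that $\Upsilon(p)=p+w(p)$ satisfies
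\[
\mathfrak F:=\A'(\Upsilon(p))-k(p)\in\Y_1 .
\]
The functionals $\mathfrak F$ and $\A'(\Upsilon(p))$ have the same forces, and $\mathsf t$ is injective on $\Y_1$. By Lemma \ref{torque},
\[
\|\mathfrak F\|\le C|\mathsf t(\mathfrak F)|\le C\|\Upsilon(p)\|_\X\|\mathfrak F\| .
\]
So $\mathfrak F=0$ for small $p$.
\end{proof}

The function $h(p)=\A(\Upsilon(p))$ is analytic on a finite-dimensional space, and $\nabla h(0)=0$. By the \L ojasiewicz gradient inequality \cite{Loj}, there is $\beta\in(0,1)$ such that
\begin{equation}\label{loj}
|h(p)-h(0)|^{1+\beta}\le C|\nabla h(p)|^2\qquad\text{for small }p.
\end{equation}
Every small $u\in\X$ can be written as
\[
u=\Upsilon(p)+w,
\]
where $p$ is the projection of $u$ on $\LL$, and $w\in\LL^\perp$ is small in $\X$.

\subsection{Proof of Theorem \ref{thm1}}
We first construct the competitor for the traces $\Gamma_u$.

\begin{lemma}\label{graphical}
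If $u\in\X$ is small, then $\D(\Gamma_u)\ge c\,|P(\Gamma_u)-P(\Gamma)|^{1+\beta}$.
\end{lemma}
\begin{proof}
By Lemma \ref{reduction}, \eqref{hess} and Taylor's formula, for $|p'|\le C\|u\|_\X$ and $\lambda\in[0,1]$ we have
\begin{equation}\label{expand}
\A(\Upsilon(p')+\lambda w)=h(p')+\tfrac12\lambda^2a(w,w)+O(\|u\|_\X)\|w\|_H^2 .
\end{equation}
For a small $\eps>0$, we raise the homogeneity of the high modes and move the low modes against the gradient of $h$:
\[
u(r)=\Upsilon\big(p-\eps(1-r)\nabla h(p)\big)+r^\eps w .
\]
Then $u(1)=u$, and $\|r\partial_ru(r)\|_{L^2}^2\le C\eps^2(|\nabla h(p)|^2+\|w\|_H^2)$. Moreover
\[
h\big(p-\eps(1-r)\nabla h(p)\big)\le h(p)-\tfrac\eps2(1-r)|\nabla h(p)|^2 .
\]
We have $\int_0^1r^2(1-r)\,dr=\frac1{12}$ and $\int_0^1r^2(1-r^{2\eps})\,dr\ge\frac\eps8$. So \eqref{sweep} and \eqref{expand} give
\[
\D(\Gamma_u)\ge\frac\eps{24}|\nabla h(p)|^2+\frac\eps{16}a(w,w)-C\eps^2\big(|\nabla h(p)|^2+\|w\|_H^2\big)-C\|u\|_\X\|w\|_H^2 .
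\]
Fix $\eps$ small and then take $\|u\|_\X$ small. By \eqref{coercive},
\[
\D(\Gamma_u)\ge c\big(|\nabla h(p)|^2+\|w\|_H^2\big).
\]
On the other hand, $|\A(u)-\A(0)|\le|h(p)-h(0)|+C\|w\|_H^2$ by \eqref{expand}. The lemma follows from \eqref{loj}.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Let $c'$ minimize $P(\cdot)+6d(\cdot,c)$ among the partitions of $\Sp$. It is tame, by the triangle inequality. Comparing $c'$ with $\Gamma$ and using \eqref{three}, we get
\[
6d(c',c)\le 3d(c',\Gamma)+6d(\Gamma,c)\le3d(c',c)+9d(\Gamma,c).
\]
Thus $d(c',\Gamma)\le4\delta$. For small $\delta$, Proposition \ref{param} and Lemma \ref{graphical} apply to $c'$.

Comparing $c'$ with $c$ gives $6d(c',c)\le P(c)-P(c')$. Hence, by \eqref{shell},
\[
\D(c)\ge\tfrac13\big(P(c)-P(c')\big)-d(c,c')+\D(c')\ge\tfrac16\big(P(c)-P(c')\big)+c_1|P(c')-P(\Gamma)|^{1+\beta}
\]
for some $c_1>0$. One of the numbers $P(c)-P(c')$ and $|P(c')-P(\Gamma)|$ is at least $\frac12|P(c)-P(\Gamma)|=\frac32|W(z)|$. Therefore, for some $\kappa>0$,
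\begin{equation}\label{deficit}
\D(c)\ge2\kappa\min\{|W(z)|,|W(z)|^{1+\beta}\}.
\end{equation}
If $W(z)\ne0$, take for $\zeta$ an almost optimal element of $\mathcal K_c$. Otherwise take $\zeta=z$.
\end{proof}

\section{Density gap}\label{sgap}

\begin{proof}[Proof of Proposition \ref{gap}]
Let $\Gamma'$ be the link of another minimizing cone, with $d(\Gamma',\Gamma)$ small. Since $\D(\Gamma')=0$, inequality \eqref{deficit} forces $P(\Gamma')=P(\Gamma)$. By \eqref{three}, $\Gamma'$ is tame, so it is a bi-Lipschitz image of $\Gamma$ by Proposition \ref{param}.

Thus the density and the bi-Lipschitz class are locally constant on the set of links. This set is compact for $d$, by Proposition \ref{basic}(2), which proves the first two assertions. For the last one, cover it by finitely many balls whose radius is half the corresponding $\delta$. Then take the largest of their exponents $\beta$, and the smallest of their radii and of their constants $\kappa$.
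\end{proof}

\section{Uniqueness of blow-ups and structure of the interface}\label{final}

\subsection{Decay of the energy}
We write $c_r$ for the trace of $\E/r$ on $\Sp$. It is defined for almost every $r$, and we only use such radii.

\begin{proposition}\label{decay}
Let $\C$ be a minimizing cone in $\R^4$ with link $\Gamma$, and let $\mu\in(0,1]$ and $\eta>0$. There is $\delta_1>0$ with the following property. Let $\E$ be a $(\Lambda,\mu)$-minimizer in $B_2$ with $\Lambda\le\delta_1$. Suppose that $\E$ is $\delta_1$-close to $\C$ in $L^1(B_2)$, and that $\Theta(\E,0)=\Theta(\C,0)$. Then
\[
d(c_r,\Gamma)\le\eta\quad\text{for }r<1,\qquad d(c_r,c_s)\le C|\log r|^{-\frac{1-\beta}{2\beta}}\quad\text{for }s<r<\tfrac12 .
\]
\end{proposition}
\begin{proof}
Put $m(r)=P(\E;B_r)$ and
\begin{gather*}
\omega(r)=\frac{m(r)}{r^3}-\Theta(\C,0)+\frac{4\Lambda}{\mu}r^\mu,\\
b(r)=\frac{P(c_r)}3-\frac{m(r)}{r^3}+\Lambda r^\mu .
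\end{gather*}
By \eqref{min}, $b(r)\ge\D(c_r)\ge0$. Let $\nu_r$ be the radial component of the unit normal to $K=K(\E)$. The coarea formula and the inequality $1-\sqrt{1-\nu_r^2}\ge\nu_r^2/2$ give
\begin{equation}\label{mono}
\omega(r_2)-\omega(r_1)\ge\frac12\int_{K\cap(B_{r_2}\setminus B_{r_1})}\frac{\nu_r^2}{|x|^3}\,d\HH^3+\int_{r_1}^{r_2}\big(3b(r)+\Lambda r^\mu\big)\frac{dr}r .
\end{equation}
So $\omega$ is nondecreasing, with $\omega(0^+)=0$. By Proposition \ref{basic}(2), $\omega(1)\to0$ as $\delta_1\to0$.

Let $\omega_j=\omega(2^{-j})$. Counting the changes of label along rays, we have
\[
d(c_r,c_s)\le\int_{K\cap(B_r\setminus B_s)}|\nu_r|\,|x|^{-3}\,d\HH^3 .
\]
By \eqref{mono} and the Cauchy--Schwarz inequality, each dyadic annulus satisfies
\begin{equation}\label{drift}
\int_{K\cap(B_{2^{-j}}\setminus B_{2^{-j-1}})}|\nu_r|\,|x|^{-3}\,d\HH^3\le C(\omega_j-\omega_{j+1})^{1/2}.
\end{equation}

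Suppose that $d(c_r,\Gamma)\le\delta$ for $2^{-j-1}<r<2^{-j}$, with $\delta$ as in Theorem \ref{thm1}. Since $b\ge0$, we have $\omega(r)\le\frac13(P(c_r)-P(\Gamma))+C\Lambda r^\mu$. So \eqref{deficit} gives $\omega(r)^{1+\beta}\le C(b(r)+\Lambda r^\mu)$ for these $r$, and \eqref{mono} gives $\omega_j-\omega_{j+1}\ge c\,\omega_{j+1}^{1+\beta}$. Distinguishing whether or not $\omega_{j+1}\ge\omega_j/2$, we obtain
\[
\omega_j-\omega_{j+1}\ge c\,\omega_j^{1+\beta},\qquad\text{hence}\qquad(\omega_j-\omega_{j+1})^{1/2}\le C\Big(\omega_j^{\frac{1-\beta}2}-\omega_{j+1}^{\frac{1-\beta}2}\Big).
\]

For small $\delta_1$, some $c_r$ with $\frac12<r<1$ is as close to $\Gamma$ as we wish. By \eqref{drift}, the trace moves by at most $C\omega_0^{1/2}$ in any one dyadic annulus. By the last inequality, it moves by at most $C\omega_0^{(1-\beta)/2}$ in total, as long as it stays within distance $\delta$ of $\Gamma$. By induction on $j$, it stays within distance $\min\{\eta,\delta\}$ at all scales. The recursion then gives $\omega_j\le Cj^{-1/\beta}$, and the rate follows by summing \eqref{drift}.
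\end{proof}

\subsection{Flatness near a fan}
Let $F$ be an $I$-fan in $\R^4$. We say that a partition $\E$ is \emph{$\eta$-flat} in a ball $B$, relative to $F$, if only labels in $I$ occur in $B$ and the following holds. For every $B_r(x)\subset B$ there is $x'$ such that, for all $i\in I$, the set $\overline{E_i}\cap B_r(x)$ lies within distance $\eta r$ of $x'+F_{\{i\}}$. The fan may be translated from ball to ball, but not rotated.

\begin{lemma}\label{flat}
For every $\eta>0$ there is $\delta>0$ such that a $(\delta,\mu)$-minimizer in $B_4$ which is $\delta$-close to $F$ in $L^1(B_4)$ is $\eta$-flat in $B_1$.
\end{lemma}
\begin{proof}
We use induction on $|I|$. The case $|I|=1$ is Proposition \ref{basic}(1). Suppose that $\E_k\to F$, with constants $\Lambda_k\to0$, and that flatness fails on balls $B_{r_k}(x_k)$ with $x_k\to x$. By Hausdorff convergence, $r_k\to0$.

If $x$ is not on the spine, then $F$ coincides near $x$ with a fan that has fewer labels. In any given ball, a translate of that fan coincides with a translate of $F$. So the induction hypothesis gives a contradiction.

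Let $x$ be on the spine. Let $Z_k$ be the set of points where a blow-up of $\E_k$ is an $I$-fan. By Lemma \ref{noholes}, $\rho_k=\dist(x_k,Z_k)+r_k\to0$. Choose $z_k\in Z_k$ with $|z_k-x_k|\le\rho_k$. By Proposition \ref{decay}, $(\E_k-z_k)/\rho_k\to F$ locally in $L^1$. As before, this forces $r_k/\rho_k\to0$. The rescaled centers are then at distance $1-o(1)$ from the rescaled sets $Z_k$. By Lemma \ref{noholes} their limit is not on the spine, and we are back in the first case.
\end{proof}

The next lemma is purely geometric.

\begin{lemma}\label{straight}
Let $\E$ be $\eta$-flat in $B_1$ relative to $F$, with $x'=0$ allowed for the ball $B_1$ itself. If $\eta$ is small, there is $\psi:\R^4\to\R^4$ with $\|\psi-\id\|_{\Lip}\le C\eta$ and $\psi(F)=\E$ in $B_{1/2}$.
\end{lemma}
\begin{proof}
Let $K_J=\bigcap_{j\in J}\overline{E_j}$. We straighten the sets $K_J$ in decreasing order of $|J|$, shrinking the ball slightly at each of the at most three steps. A change of variables that is $C\eta$-close to the identity in the Lipschitz norm preserves the hypotheses, with $C\eta$ in place of $\eta$. So assume that $K_{J'}=F_{J'}$ whenever $|J'|>j$, and let $|J|=j\ge2$.

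Let $L$ be the span of $F_J$, let $\pi$ be the orthogonal projection on $L$, and let $\partial F_J=\bigcup_{J'\supsetneq J}F_{J'}$. By flatness at the scale of their distance, any two points of $K_J$ differ by a vector that makes an angle at most $C\eta$ with $L$. So $K_J$ is the graph of a $C\eta$-Lipschitz function $g_J$ over the relatively closed set $\pi(K_J)$. This function vanishes on $\partial F_J\subset K_J$.

We claim that $\pi(K_J)\setminus\partial F_J$ is open in $L$. Let $z\in K_J$ with $\pi z\notin\partial F_J$. Then $z$ lies in no $K_{J'}=F_{J'}$ with $J'\supsetneq J$. So only labels in $J$ occur in a small ball $B_r(z)$. The other chambers of the translate $x'+F$ given by flatness must then avoid $B_{cr}(z)$, since each of them is a convex cone with nonempty interior. Also $z$ is within $C\eta r$ of $x'+F_J$. Applying (KKM) to small simplices orthogonal to $L$, we find points of $K_J$ over a neighborhood of $\pi z$. This proves the claim.

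The complement of $\partial F_J$ in a ball of $L$ centered at $0$ has at most two components, the inside and the outside of $F_J$. At unit scale, (KKM) shows that $\pi(K_J)$ meets the first, and flatness shows that it does not contain the second. Hence $\pi(K_J)=F_J$.

For distinct $J,\tilde J$ with $j$ elements and $p\in F_J$, we have $\dist(p,\partial F_J)\le C\dist(p,F_{\tilde J})$. So the $g_J$ together form a $C\eta$-Lipschitz function on the union of these $F_J$. Extend it to a function $g$ on $\R^4$ with $\|g\|_{\Lip}\le C\eta$. The inverse of $\id+g$ straightens all the $K_J$ with $|J|\ge j$.

After the step $j=2$ the two interfaces coincide. The labels agree by closeness at unit scale.
\end{proof}

\subsection{Proof of Theorem \ref{thm2}}
We may assume that $x_0=0$.

\textbf{Step 1.} Let $\C$ be any blow-up at $0$. For a suitable small $\rho$, the partition $\E/\rho$ satisfies the hypotheses of Proposition \ref{decay}. So the traces $c_r$ converge as $r\to0$, at the stated rate, and the limit can only be the link $\Gamma$ of $\C$. Integrating in the radius gives (1).

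\textbf{Step 2.} Near a point $q\in\Sp$, the link is defined by a $C^{1,\alpha_0}$ submersion $y$. Complete $y(x/|x|)$ and $\log|x|$ to a chart of $\R^4$ near $q$. In this chart $\C$ is a fan $F$. We claim that, on a fixed ball of the chart, $\E/\rho$ is $\eta(\rho)$-flat relative to $F$, with $\eta(\rho)\to0$ as $\rho\to0$.

Otherwise $\eta$-flatness fails, for a fixed $\eta$ and a sequence $\rho_k\to0$, on balls whose centers converge to a point $x$. Since $\E/\rho_k\to\C$, the radii of these balls tend to $0$. The blow-up of $\C$ at $x$ is a fan $F'$. By Lemma \ref{flat}, for every $\eta'>0$ the partitions $\E/\rho_k$ are eventually $\eta'$-flat relative to $F'$ in a fixed neighborhood of $x$. The chart is $C^1$, and its differential at $x$ maps $F'$ to the blow-up of $F$ at the corresponding point. For small $\eta'$ this is a contradiction.

By Lemma \ref{straight}, near $q$ the partition $\E/\rho$ is defined by a map that tends to $y$ in the Lipschitz norm. Cover $\Sp$ by finitely many such neighborhoods, and use the coordinates $(t,\theta)=(\log|x|,x/|x|)$. Lemma \ref{gauge} applies on $M=(-\infty,\log r)$, with a constant $\eta$ that tends to $0$ with $r$. It gives a family $u(t)$ such that
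\[
\Psi(s\theta)=s\,\Phi_{u(\log s)}(\theta)
\]
carries $\C$ to $\E$ in $B_r$, and $\Lip(\Psi-\id)\to0$ as $r\to0$. This proves (2).

\textbf{Step 3.} Let $x_k\to0$ be points of $K(\E)\setminus\{0\}$, and let $\C_k$ be the blow-up at $x_k$. By (2), $\C_k$ is the image of a fan under a map that fixes $0$ and whose difference from the identity has Lipschitz constant $o(1)$. So a subsequence converges to a fan $F$. By Proposition \ref{gap}, $\Theta(\C_k,0)=\Theta(F,0)$ for large $k$.

The spine of $F$ contains a line. By Lemma \ref{noholes}, $\C_k$ has this same density at some point other than $0$. By Proposition \ref{basic}(3) and Theorem \ref{taylor}, $\C_k$ is a fan. This proves (3). \qed

\appendix
\section{Two facts on almost minimizers}

\begin{proof}[Proof of the first assertion of Proposition \ref{basic}(1)]
Let $v(\rho)=|E_i\cap B_\rho(x)|$. Give $E_i\cap B_\rho(x)$ to the chamber that shares the largest part of its boundary in $B_\rho(x)$. By \eqref{min} and the isoperimetric inequality,
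\[
v(\rho)^{\frac{d-1}d}\le C\big(v'(\rho)+\Lambda\rho^{d-1+\mu}\big)\qquad\text{for a.e. }\rho .
\]
If $v(r/2)^{(d-1)/d}>2C\Lambda r^{d-1+\mu}$, integrating over $(r/2,r)$ gives $v(r)\ge cr^d$. So, if $v(r)/r^d$ and $\Lambda r^\mu$ are small, then $v(r/2)\le C(\Lambda r^\mu)^{d/(d-1)}r^d$. Iterating, we see that $E_i$ has density zero at $x$. The same argument applies at every point of $B_{r/2}(x)$.
\end{proof}

\begin{lemma}\label{almgren}
Let $K$ be the interface of a $(\Lambda,\mu)$-minimizer in $\Omega\subset\R^d$. Let $\phi$ be a Lipschitz map which equals the identity outside a compact subset of $B=B_r(x)\Subset\Omega$, $r\le1$, and maps $B$ into itself. Then
\[
\HH^{d-1}(K\cap B)\le\HH^{d-1}(\phi(K)\cap B)+\Lambda r^{d-1+\mu}.
\]
\end{lemma}
\begin{proof}
The degrees $\deg(\phi,E_i\cap B,\cdot)$ are locally constant on $B\setminus\phi(K)$, and their sum is $1$. Near $\partial B$ they are the characteristic functions of the $E_i$. Label each point of $B\setminus\phi(K)$ by the least $i$ for which the degree is not zero. This gives a competitor whose interface in $B$ lies in $\phi(K)$, and we conclude by \eqref{min}.
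\end{proof}

\end{document}
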